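# Permanents in irreducible characters: an obstruction to Kazhdan–Lusztig formulas in type Q

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simple modules over quiver Hecke algebras of type C, in characteristic zero, in which certain weight spaces have dimension 0 or 1 according to whether a permanent with one negative entry vanishes. We deduce that, unless the counting hierarchy collapses, the irreducible characters of the quantum queer supergroup at roots of unity have no signed combinatorial formula, and in particular no formula of Kazhdan–Lusztig type. The same holds for Hecke–Clifford superalgebras, for category $\mathcal O$ of $\mathfrak q_n(\mathbb C)$, and for the modular decomposition numbers of symmetric groups.

## 1. Introduction

### 1.1 The problem and previous work

Du, Gu, Li and Wan [DGLW1, DGLW2] realize the quantum queer supergroup through the superalgebras

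$$\mathcal Q_q(n,r)=\operatorname{End}_{\mathcal H^c_r}\Big(\bigoplus_{\nu\in\Lambda(n,r)}x_\nu\mathcal H^c_r\Big)$$

of [DW], where $\mathcal H_r^c$ is the Hecke–Clifford superalgebra. One of their stated goals is the polynomial representation theory at roots of unity, that is, the theory of $\mathcal Q_q(n,r)$-supermodules. Its central problem is to find the irreducible characters. For quantum $\mathfrak{gl}_n$ over $\mathbb C$, Kazhdan–Lusztig polynomials give the answer (see [VV]). In type Q the following is known.

* Integral presentations and Frobenius morphisms have been constructed [CLZ, FS].
* Brundan and Kleshchev [BK1] classified the simple $\mathcal H^c_r$-supermodules at odd roots of unity. Leclerc and Thibon [LT] proposed a canonical basis formula for the related spin decomposition numbers. It is no longer expected to hold in general [Fa].
* For the half-integer blocks of category $\mathcal O$ of $\mathfrak q_n$, Brundan and Davidson [BD] proved a conjecture of Cheng, Kwon and Wang [CKW] identifying the multiplicities with those of a categorically defined basis of Webster. Examples of Tsuchioka in [BD] show that this is not Lusztig's canonical basis. Brundan and Davidson point out the lack of an elementary algorithm for it.

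For symmetric groups, Williamson [Wi] disproved the James conjecture. Ikenmeyer, Pak and Panova [IPP] used complexity theory to exclude *positive* formulas for squares of ordinary characters. *Signed* formulas exist for large families of structure constants [PR].

The counterexamples above each refute one proposed formula. They leave open that a different Hecke algebra, Fock space or bar involution gives the answer. We give an obstruction to all such formulas at once.

### 1.2 Counting formulas

Partitions, weights and primes are written in unary. The class GapP consists of differences of two #P functions. These are signed counts of objects of polynomial size that can be recognized in polynomial time. GapP is closed under sums over strings of polynomial length and under products of polynomially many factors [FFK].

Consider posets whose labels and chains have polynomial length. The closure properties give two facts.

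* **(G1)** The inverse of a unitriangular GapP matrix is in GapP, since its entries are alternating sums over chains.
* **(G2)** Suppose a bar involution has a unitriangular matrix $(r_{xy}(t))$ with polynomially bounded degrees and coefficients in GapP. Then the coefficients of its canonical basis are in GapP. Indeed, $p_{xy}$ is the positive-degree part of $\sum_{x<z\le y}r_{xz}\overline{p_{zy}}$, and unrolling this recursion gives a sum over chains and exponents.

In particular, Kazhdan–Lusztig polynomials of finite and affine symmetric groups have coefficients in GapP, because $R$-polynomials are sums over subexpressions.

**Definition.** A sequence of integer-valued functions $f_m$, on inputs of length polynomial in $m$, has a *counting formula* if

$$f_m(x)=F(a_m,x)/d_m$$

for one $F\in\mathrm{GapP}$ and some strings $a_m$ and positive integers $d_m$ of polynomial bit length.

The string $a_m$ is arbitrary. It can contain a highest weight or any other label of a module.

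The counting hierarchy CH is the union of the classes $\mathrm C_1\mathrm P=\mathrm{PP}$ and $\mathrm C_{k+1}\mathrm P=\mathrm{PP}^{\mathrm C_k\mathrm P}$. It is conjectured not to collapse to a finite level.

### 1.3 Results

**Theorem A.** *There are three sequences of simple supermodules over $\mathbb C$, with ranks, degrees, highest weights and orders of $q$ polynomially bounded in $m$, such that a counting formula for any one of the following implies $\mathrm{CH}=\mathrm C_3\mathrm P$:*

1. *the weight multiplicities of $\mathcal Q_q(r,r)$-supermodules $\mathbf L_m$, where $q$ is a root of unity of odd order;*
2. *the formal characters of $\mathcal H_r^c$-supermodules $D_m$, for the same $q$;*
3. *the coefficients of $\operatorname{ch}\mathcal L_m$ in terms of Verma characters, where $\mathcal L_m$ is a highest weight $\mathfrak q_n$-supermodule with half-integer weights.*

*The same collapse follows if the multiplicities $[M(\lambda):L(\mu)]$ for $\mathfrak q_n$ are in GapP.*

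**Theorem B.** *If the decomposition numbers $(p,\lambda,\mu)\mapsto[S^\lambda:D^\mu]$ of the symmetric groups are in GapP, then $\mathrm{CH}=\mathrm C_3\mathrm P$.*

Both rest on an unconditional theorem. For $m\ge2$, let $\mathcal A_m$ be the set of $m\times m$ matrices with first row $(1,-1,0,\dots,0)$, all other entries in $\{0,1\}$, and no zero column. Let $\mathcal A_m^+$ be the set of $m\times m$ zero-one matrices with no zero column. Write $[P]$ for the truth value, 0 or 1, of a statement $P$.

**Theorem C.** *Let $\Bbbk$ be a field of characteristic different from 2. There are $l=l(m)=O(m^4)$, a simple module $L_m$ over the quiver Hecke algebra of type $C_l$, and words $\mathbf j_A$ of length $O(m^6)$, computable from $A$ in polynomial time, such that*

$$\dim e(\mathbf j_A)L_m=[\operatorname{per}A\ne0\text{ in }\Bbbk]\qquad\text{for all }A\in\mathcal A_m .$$

*The same holds in type A with $\mathcal A_m^+$ in place of $\mathcal A_m$.*

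Theorems A and B are conditional lower bounds. The order of $q$ and the prime $p$ grow with the input, and we make no claim for a fixed order or prime. We do not treat the integer blocks of $\mathfrak q_n$. Descriptions by ranks of large matrices, such as $p$-canonical bases, are not excluded.

The idea of placing an interesting integer in a $1\times1$ intersection form is Williamson's [Wi]. The module in §2 is a seminormal form in the spirit of [EM].

## 2. A particle model

### 2.1 The algebra

Number the nodes of $C_l$ by *colours* $0,1,\dots,l-1$, with $0$ the long node. Put

$$P_{01}(u,v)=v^2-u,\qquad P_{i,i+1}(u,v)=v-u\quad(i\ge1),$$

and $P_{ij}=1$ for all other $i\neq j$.

Fix a multiset of $N$ colours. The quiver Hecke algebra $R$ has generators $e(\mathbf i),x_k,\psi_k$, where $\mathbf i$ runs over the words with this content. It acts faithfully on tuples of polynomials $f_{\mathbf i}\in\Bbbk[x_1,\dots,x_N]$ [KL, R1]. The $e(\mathbf i)$ project, the $x_k$ multiply, and

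$$(\psi_kf)_{\mathbf i}=\begin{cases}\partial_kf_{\mathbf i}&i_k=i_{k+1},\\ P_{i_ki_{k+1}}(x_k,x_{k+1})\,s_kf_{s_k\mathbf i}&i_k\ne i_{k+1},\end{cases}\qquad \partial_k=\frac{1-s_k}{x_k-x_{k+1}}.$$

There is an anti-involution $*$ fixing the generators. Since the diagram is a tree, the usual sign and scalar conventions agree with this one after rescaling the generators (over $\mathbb C$ in type C, and over any field in type A).

### 2.2 Histories

We have $n$ particles moving forward on the sites $1,2,3,\dots$.

* The *ordinary* particles start at the sites $5,\dots,n$. Each such particle $a$ has an indeterminate $z_a$ as its parameter.
* Four *special* particles start unborn. They form two pairs, with parameters $z_a=\pm y_1$ and $z_a=\pm y_2$.

The particles are partitioned into *species*. The species have distinct *destinations*, namely the sites $n^2+n+1,\ n^2+n+2,\dots,l$. The special particles form one species, with the smallest destination. A particle *outranks* another if its destination is larger.

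A move of colour $0$ places an unborn pair $\pm y_i$ at site 1, and has *value* $y_i^2$. A move of colour $k\ge1$ takes a particle $a$ from site $k$ to site $k+1$, and has value $z_a$.

A *history* $h$ is a sequence of moves bringing every particle to its destination. All histories are orderings of the same set of $N$ moves, and we take $R$ with this content. The *word* of $h$ is its sequence of colours, and $x_k(h)$ is the value of its $k$-th move.

For type A, omit the special particles and start the ordinary ones at $1,\dots,n$. Everything in §§2–3 then holds with the references to births deleted.

Let $S$ be the polynomial ring over $\Bbbk$ in the indeterminates, all of degree 1. Let $\mathfrak m$ be its ideal of polynomials without constant term and $K$ its fraction field. Let $\mathcal F$ be the space of $K$-valued functions on histories.

Define $d_k(h)=\prod(x_k(h)-z)$, where $z$ runs over the parameters of the other particles at the site being left. For a birth, $z$ runs over the values of the other unborn pairs. Put

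$$\Delta(h)=\prod_kd_k(h),\qquad\langle f,g\rangle=\sum_h\frac{f(h)g(h)}{\Delta(h)}.$$

**Lemma 1.** *Evaluation of polynomials at histories makes $\mathcal F$ an $R$-module, and $\langle af,g\rangle=\langle f,a^*g\rangle$.*

*Proof.* Distinct moves of one colour have distinct values. So evaluation of polynomials with coefficients in $K$ is surjective. It intertwines $\psi_k$ with the operator

$$(\psi_kf)(h)=\begin{cases}\dfrac{f(h)-f(s_kh)}{x_k(h)-x_{k+1}(h)}&i_k=i_{k+1},\\[2mm] P_{i_ki_{k+1}}(x_k(h),x_{k+1}(h))\,f(s_kh)&i_k\neq i_{k+1},\end{cases}\tag{1}$$

where $\mathbf i$ is the word of $h$. This formula makes sense: $s_kh$ fails to be a history only if the two moves are successive moves of one particle, and then the factor $P$ vanishes.

It remains to see that $\psi_k$ is self-adjoint. If the two colours are equal, then $\Delta(s_kh)=-\Delta(h)$. If they differ by at least two, then $\Delta(s_kh)=\Delta(h)$. If they are $i,i+1$ in this order, the first move adds a particle, or a pair, to the site that the second move leaves. Hence

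$$\Delta(h)=P_{i,i+1}(x_k(h),x_{k+1}(h))\,\Delta(s_kh).$$

In each case (1) is self-adjoint. ∎

The evaluations of polynomials with coefficients in $S$ form an $R$-submodule $\mathcal F_S$. It consists of $S$-valued functions.

### 2.3 A simple module

Define a word $\mathbf u$ by listing the moves species by species, in decreasing rank, and within each species by increasing colour. Let $Y$ be the Young subgroup permuting positions with the same species and colour.

The histories with word $\mathbf u$ form one free $Y$-orbit. Indeed, the last colour needed by the top species occurs only in the first segment of $\mathbf u$. So that species makes all its moves there and uses up the segment. Now use induction.

Call $(a,b)$ an *overtaking pair* if $a$ outranks $b$ but starts behind it. Put $\Delta_0=\prod(z_a-z_b)$, the product over overtaking pairs. On histories with word $\mathbf u$, the function $\Delta$ is $\Delta_0$ times the Vandermonde product for $Y$.

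Let $w_0$ be the longest element of $Y$, and $x^\rho$ the staircase monomial with $\partial_{w_0}x^\rho=1$. Let $1_{\mathbf u}\in\mathcal F_S$ be the indicator function of the word $\mathbf u$. Put

$$\varepsilon=\psi_{w_0}x^\rho e(\mathbf u),\qquad\xi=x^\rho1_{\mathbf u}.$$

Then $\varepsilon$ is an idempotent, and

$$\varepsilon\mathcal F=K1_{\mathbf u},\qquad\psi_{w_0}\xi=1_{\mathbf u},\qquad\varepsilon^*\xi=\xi,\qquad\langle1_{\mathbf u},\xi\rangle=\Delta_0^{-1}.\tag{2}$$

So $\varepsilon R\varepsilon$ acts on $1_{\mathbf u}$ by a homomorphism $\chi:\varepsilon R\varepsilon\to S$. Let $\chi_0$ be its reduction modulo $\mathfrak m$, and define

$$L=R\varepsilon\big/\{a:\chi_0(\varepsilon Ra)=0\}.$$

This module is simple. If the class of $a$ is nonzero, then $\chi_0(ba)=1$ for some $b\in\varepsilon R$, and $ba$ has the same class as the generator $\varepsilon$.

Homogeneous symmetric polynomials of positive degree in $x_1,\dots,x_N$ are central and act on $L$ as zero. Hence $L$ is finite dimensional and $x_k^NL=0$. By construction,

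$$\dim e(\mathbf j)L=\text{rank of the pairing }\ \varepsilon Re(\mathbf j)\times e(\mathbf j)R\varepsilon\to\Bbbk,\quad(b,a)\mapsto\chi_0(ba).\tag{3}$$

## 3. Computing weight spaces

### 3.1 Programs

A *program* is a sequence of at most $n^2$ numbers $k\in\{1,\dots,n-1\}$. It defines a word $\mathbf j$ in three parts.

1. **Prefix.** Begin with $0,1,2,3,1,2,0,1$. The particles now occupy the sites $1,\dots,n$. The sites $4,3,2,1$ carry parameters $y,-y,y',-y'$, where $(y,y')$ is any of the eight signed permutations of $(y_1,y_2)$.
2. **Meetings.** For each entry $k$, number the particles from the front. Advance particles $1,\dots,k-1$ by one site each, in that order. Walk particle $k+1$ to the site of particle $k$. Then make one move from that site. We say that these two particles *meet*.
3. **Final walk.** For $k=1,\dots,n$, walk the $k$-th particle to the $k$-th largest destination, counted with multiplicity.

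Each meeting advances the front by at most one site. So no destination is reached before the final walk.

A *regular run* is an execution in which the higher-ranked particle steps forward at every meeting of different species. The program is *admissible* if, in every regular run,

* no two particles of different species meet twice, and
* the particles are in order of rank before the final walk, with the highest in front.

Fix an admissible program.

**Lemma 2.** *The set $\Omega$ of histories with word $\mathbf j$ is the set of regular runs.*

*Proof.* Call a history *greedy* if no particle ever leaves a site that contains a particle outranking it. The greedy histories with word $\mathbf j$ are exactly the regular runs.

Suppose $h\in\Omega$ is not greedy. At the first offending move, let $a$ be the moving particle and $b$ a particle of highest rank at its site. Now $a$ is ahead of $b$, but it finishes behind $b$. So they share a site again later.

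Exchange the names $a$ and $b$ between these two moments. This gives a history with the same word whose first offending move, if any, is later. Repeating the process ends with a greedy history. The last exchange shows that two particles of different species meet twice in it. This contradicts admissibility. ∎

A *choice* is a step at which a regular run has two options. The choices are the first birth, the two moves that split a newborn pair, and the last move of each meeting within one species. Let $T(h)$ be the product of the $d_k(h)$ over the choices.

Every overtaking pair meets exactly once. Call any other meeting of different species a *touch*. On $\Omega$ we then have

$$\Delta=\Delta_0\,T\,E,\qquad E(h)=\prod_{\text{touches}}(z_a-z_b),\tag{4}$$

where $a$ is the higher-ranked particle of the touch.

Let $B=e(\mathbf j)\mathcal F_S$. This is the graded $S$-algebra of functions on $\Omega$ generated by the $x_k$. Put

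$$\int f=\sum_{h\in\Omega}\frac{f(h)}{T(h)}.$$

**Lemma 3.** *The algebra $B$ is $S$-free of rank $|\Omega|$, and $(f,g)\mapsto\int fg$ is a perfect $S$-valued pairing on $B$.*

*Proof.* Let $B_t$ be generated by $x_1,\dots,x_t$. For each site and species, consider the monic polynomial whose roots are the parameters present after $t$ moves. Do the same for the values of the unborn pairs.

These polynomials have coefficients in $B_t$. Indeed, move $t$ divides one of them by $X-x_t$ and multiplies another by $X-x_t$, or by $X^2-x_t$ for a birth.

If step $t+1$ is not a choice, then $x_{t+1}$ is the root of one of these polynomials of degree one. So $B_{t+1}=B_t$.

At a choice, $x=x_{t+1}$ runs over the two distinct roots of a monic quadratic $p$ over $B_t$. Thus $B_{t+1}$ is free over $B_t$ with basis $1,x$. The corresponding factor of $T$ is $p'(x)$. Summing $f/p'(x)$ over the two roots sends $1$ to $0$ and $x$ to $1$. This defines a perfect pairing over $B_t$. Composing these maps proves the lemma. ∎

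**Lemma 4.** *We have $E\in e(\mathbf j)R\,1_{\mathbf u}$.*

*Proof.* By Lemma 2, each position of $\mathbf j$ has a well-defined species and colour. Let $w$ be the permutation taking $\mathbf u$ to $\mathbf j$ that preserves the order of positions with the same species and colour. It has minimal length in $wY$. We show that $\psi_w1_{\mathbf u}=E$, for any reduced expression of $w$.

Fix $h\in\Omega$. The histories with word $\mathbf u$ form the orbit $Yw^{-1}h$. Expand $(\psi_w1_{\mathbf u})(h)$ using (1). By minimality of $w$, only the term using every transposition can contribute. Its intermediate orderings are histories, because a reduced expression never exchanges two moves that have the same order in $h$ and $w^{-1}h$.

This term is a product over the pairs of moves inverted by $w$. An inverted pair within one species has the larger colour first in $h$, so it contributes 1.

Now let $a$ outrank $b$, and consider the move of $a$ from site $k$. It is inverted with exactly those moves of $b$ that precede it in $h$. Such a move of colour $k-1$ contributes $z_a-z_b$. One of colour $k$ contributes $(z_a-z_b)^{-1}$. The others contribute 1. So the exponent of $z_a-z_b$ is

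$$[b\text{ is at site }k\text{ at that moment}]-[b\text{ starts at site }k].$$

Summing over the moves of $a$ gives the number of meetings of $a$ and $b$, minus 1 if they are an overtaking pair. This is the exponent in $E(h)$. ∎

**Proposition 5.** *If $\deg E=\deg T$, then $\int E\in\Bbbk$ and $\dim e(\mathbf j)L=[\int E\ne0]$.*

*Proof.* Put $J=e(\mathbf j)R1_{\mathbf u}$. By (2),

$$J=\{a1_{\mathbf u}:a\in e(\mathbf j)R\varepsilon\}=\{b^*\xi:b\in\varepsilon Re(\mathbf j)\}.$$

For such $b$ and for $f\in B$, write $bf=\lambda_b(f)1_{\mathbf u}$. Then $\lambda_b(f)\in S$, since $bf\in\mathcal F_S$. By Lemma 1, (2) and (4),

$$\lambda_b(f)=\Delta_0\langle bf,\xi\rangle=\Delta_0\langle f,b^*\xi\rangle=\int f\,\frac{b^*\xi}{E}.$$

Lemma 3 now gives $b^*\xi/E\in B$. Hence $J=EJ'$ for a subspace $J'\subseteq B$. By Lemma 4, $J'$ contains all polynomials over $\Bbbk$ in the $x_k$. So $J'$ maps onto $B/\mathfrak mB$.

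If $a1_{\mathbf u}=Ef$ and $b^*\xi=Eg$, then $\chi(ba)=\int Efg$. By (3), $\dim e(\mathbf j)L$ is therefore the rank of the form

$$(f,g)\mapsto\int Efg\pmod{\mathfrak m}$$

on $B/\mathfrak mB$. For homogeneous $f,g$, the integral has degree $\deg f+\deg g$. It vanishes modulo $\mathfrak m$ unless both are constants. ∎

## 4. Proof of Theorem C

### 4.1 The species

Put $m'=m+10$. For $1\le u\le m$ and $1\le c\le m'$, take the following species:

* $U_1$, the four special particles;
* $U_u$ for $u\ge2$, with two particles;
* $W_{uc}$, with two particles;
* $V_c$, with $m$ particles.

Each species starts as a consecutive block. The initial order, from back to front, is

$$(U_1,W_{1m'},\dots,W_{11}),\ \dots,\ (U_m,W_{mm'},\dots,W_{m1}),\ V_1,\dots,V_{m'}.$$

The order of increasing rank is

$$U_1,\dots,U_m,\ (W_{m1},\dots,W_{11},V_1),\ \dots,\ (W_{mm'},\dots,W_{1m'},V_{m'}).$$

Thus $n=O(m^2)$, $l=O(m^4)$ and $N=O(m^6)$. Let $L_m$ be the simple module of §2.3. It depends only on $m$ and $\Bbbk$.

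### 4.2 The program

Given $A\in\mathcal A_m$, define an $m\times m'$ zero-one matrix $\tilde A$. Its first row has ones exactly in columns $1,\dots,12$. In the other rows, columns $11,1,13,14,\dots,m'$ carry columns $1,2,3,4,\dots,m$ of $A$, and the ten remaining *auxiliary* columns are zero.

Let $n_c$ be the $c$-th column sum. Then $1\le n_c\le m$, and $n_c=1$ for auxiliary columns.

We use three operations on blocks.

* The *internal meeting* $\partial_k$ is a meeting of the $k$-th and $(k+1)$-st particles of a block, counted from the front.
* A block *overtakes* the lower-ranked block just ahead of it. Each particle of one meets each particle of the other once, and both internal orders are preserved.
* A block *touches* the higher-ranked block just ahead of it. Their two adjacent particles meet, and the order is unchanged.

The program has four stages.

**Stage 0.** Perform $\partial_1$ in each $U_u$ with $u\ge2$, and in each $W_{uc}$ with $\tilde A_{uc}=1$. In $V_c$ perform the $n_c-1$ meetings $\partial_{m-n_c+1},\dots,\partial_{m-1}$, in this order.

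**Stage 1.** For each $u$, and for $c=m',\dots,1$, let $U_u$ touch $W_{uc}$ if $\tilde A_{uc}=1$. Then, in either case, let $W_{uc}$ overtake $W_{u,c-1},\dots,W_{u1}$.

For $u=1$, insert seven internal meetings of $U_1$ among its twelve touches $\tau_c$, in the following order from left to right:

$$\tau_{12}\tau_{11}\ \ \partial_2\,\partial_1\tau_{10}\tau_9\,\partial_1\tau_8\tau_7\ \ \partial_2\partial_1\tau_6\tau_5\tau_4\ \ \partial_2\partial_1\tau_3\tau_2\tau_1.\tag{5}$$

**Stage 2.** Use a shortest sequence of exchanges of adjacent blocks to reach

$$U_1,\dots,U_m,\ (W_{11},\dots,W_{m1},V_1),\ \dots,\ (W_{1m'},\dots,W_{mm'},V_{m'}).$$

This order differs from the rank order only on the pairs $W_{uc},W_{u'c}$. Those pairs are not exchanged in this stage. So every exchange is an overtaking.

**Stage 3.** For each $c$, and for $u=m,\dots,1$, let $W_{uc}$ overtake $W_{mc},\dots,W_{u+1,c}$. Then let it touch $V_c$ if $\tilde A_{uc}=1$.

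The blocks end in rank order. Each pair of blocks takes part in at most one overtaking or touch. There are fewer than $n^2$ meetings. So the program is admissible. Let $\mathbf j_A$ be its word.

Let $e$ be the number of ones in $\tilde A$. Then $\deg E=2e$. The prefix contributes $4yy'(y^2-y'^2)$ to $T$. Therefore

$$\deg T=4+7+(m-1)+e+\sum_c(n_c-1)=2e.$$

By Proposition 5, it remains to prove that $\int E=\operatorname{per}A$.

### 4.3 The integral

Choices in different species are independent, so we can integrate one species at a time. Since $\int E$ is a constant, we may work modulo $\mathfrak m$.

Write $X_1,X_2,\dots$ for the current parameters of a block, from the front. Summing over the internal meeting $\partial_k$ applies the divided difference $\partial_k$ in these variables. Later meetings are summed first.

**The blocks $V_c$.** Let $b_c=-X_m$ after Stage 0. Applying $\partial_{m-n_c+1}\cdots\partial_{m-1}$ to $b_c^k$ gives the complete symmetric polynomial of degree $k-n_c+1$ in the negatives of $n_c$ initial parameters. Hence

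$$\int_{V_c}b_c^k\equiv[k=n_c-1].\tag{6}$$

In particular, we may put $b_c=0$ for auxiliary columns.

**The blocks $W_{uc}$ with $\tilde A_{uc}=1$.** Let $w=X_1$ after Stage 0. Then $X_2\equiv-w$ and $w^2\equiv0$, and integration takes the coefficient of $w$. The two touches contribute $(w+X_1^{U_u})(w+b_c)$. The integral is $X_1^{U_u}+b_c$, where $X_1^{U_u}$ is taken at the time of the touch.

**The blocks $U_u$ with $u\ge2$.** Integration takes the coefficient of $X_1$ in $\prod_c(X_1+b_c)^{\tilde A_{uc}}$. Treating the $b_c$ as formal variables, this is

$$\prod_cb_c^{\tilde A_{uc}}\cdot\sum_c\tilde A_{uc}\,b_c^{-1}.\tag{7}$$

**The block $U_1$.** We apply the operator (5) to 1, where $\tau_c$ is multiplication by $X_1+b_c$. Only $b_1$ and $b_{11}$ survive. Put $\omega_k=X_1+\dots+X_k$. We have

$$\partial_2\partial_1X_1^2=1,\qquad\partial_2\partial_1X_1^3=\omega_3,\qquad\partial_1X_1^2=\omega_2,\qquad\partial_2\omega_2^2=\omega_1+\omega_3.$$

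Also $\partial_k$ commutes with multiplication by $\omega_i$ for $i\ne k$. Reading the four groups of (5) from right to left gives

$$f=(b_1+\omega_3)\cdot\omega_3\cdot(\omega_1+\omega_3)\cdot\omega_1(b_{11}+\omega_1).$$

After the prefix, $\omega_1=y$ and $\omega_3=y'$. It remains to sum $f/\big(4yy'(y^2-y'^2)\big)$ over the eight signed permutations.

Modulo $\mathfrak m$, this operation sends $y^3y'$ to $1$, sends $yy'^3$ to $-1$, and kills every other monomial in $y,y'$. The part of $f$ of degree four in $y,y'$ is $yy'(y+y')(b_1y+b_{11}y')$. So the integral is

$$b_1-b_{11}=b_1b_{11}\,(b_{11}^{-1}-b_1^{-1}).\tag{8}$$

Now relabel the non-auxiliary columns by the columns $v$ of $A$. The product of (8) and the expressions (7) is

$$\prod_vb_v^{n_v}\cdot\prod_{u=1}^m\Big(\sum_vA_{uv}b_v^{-1}\Big).$$

By (6) we take the coefficient of $\prod_vb_v^{n_v-1}$. This coefficient is $\operatorname{per}A$.

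In type A, take $m'=m$ and $\tilde A=A$, omit the prefix, and treat $U_1$ like the other $U_u$. Then $\deg T=m+e+(e-m)=\deg E$, and (7) holds for every row. This proves Theorem C. ∎

The long root enters only through the minus sign in (8). In type A over $\mathbb C$, the condition $\operatorname{per}A\ne0$ just asks for a perfect matching, which can be decided in polynomial time.

## 5. A zero test collapses the hierarchy

**Proposition 6.** *If the functions $A\mapsto[\operatorname{per}A\ne0]$ on $\mathcal A_m$ have a counting formula, then $\mathrm{CH}=\mathrm C_3\mathrm P$.*

*Proof.* Let $F$ be the GapP function in the formula. Call a triple $(1^m,a,d)$ *good* if $d>0$ and $F(a,A)=d\,[\operatorname{per}A\ne0]$ for all $A\in\mathcal A_m$. Good triples of polynomial size exist. Goodness is decidable in $\mathrm{coNP}^{\mathrm{PP}}$.

*Step 1: certifying a permanent by zero tests.* Let $C$ be an $s\times s$ zero-one matrix. In polynomial time we can either find that $\operatorname{per}C=0$, or permute the columns so that the diagonal consists of ones. In the second case let $p_t\ge1$ be the permanent of the leading $t\times t$ submatrix $C_t$, and put $p_0=1$.

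Recall that a permanent counts weighted cycle covers of a directed graph. For any integer $\alpha\ge0$, binary expansion gives an acyclic graph with $O(\log(\alpha+2))$ vertices and exactly $\alpha$ paths from its source to its sink.

Given $\alpha,\beta\geq 0$, enlarge the graph of $C_t$ as follows.

* Add a vertex $0$ and an edge $t\to0$.
* Add the acyclic graphs for $\alpha$ and $\beta$, with a loop at each of their vertices.
* Join $0$ to the two sources, by edges of weights $1$ and $-1$ respectively.
* Join the first sink to $0$ and the second sink to $t$.

The cycle through $0$ either returns through the first graph, or passes through the second graph and then uses $t\to0$. So the permanent is $\alpha p_t-\beta p_{t-1}$. After permuting columns and padding with an identity block, the matrix lies in $\mathcal A_m$, for any $m$ at least its size.

By induction on $t$, a sequence $k_0=1,k_1,\dots,k_s$ satisfies

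$$k_{t-1}p_t-k_tp_{t-1}=0\qquad(1\le t\le s)$$

if and only if $k_t=p_t$ for all $t$. Let $A_1,\dots,A_s$ be the matrices expressing these tests. For a good triple with $m$ sufficiently large, $\prod_t(d-F(a,A_t))$ equals $d^s$ on the correct sequence and $0$ on every other sequence with entries below $2^{s^2}$.

*Step 2: removing one oracle.* By Valiant's theorem [Va], a language $X\in\mathrm C_2\mathrm P$ is decided by the sign of a signed count of the paths of a polynomial-time machine with an oracle for zero-one permanents.

Replace each oracle call by a sum over sequences $(k_t)$, weighted by the product above, and continue with the answer $k_s$. Pad every path with factors $d$ so that all paths have equally many factors. The result is a GapP function of the input and the triple. For a good triple it is a positive multiple of the original signed count.

Hence there is $X'\in\mathrm{PP}$ such that $x\in X\iff(x,1^m,a,d)\in X'$, for every good triple with $m$ above a fixed polynomial in $|x|$.

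*Step 3.* Let $X\in\mathrm C_4\mathrm P$. Apply Step 2 three times, starting with the innermost oracle and passing the triples along with the input. Then $x\in X$ if and only if there exist three good triples, of suitable polynomial sizes, that satisfy a PP condition together with $x$. Thus

$$X\in\mathrm{NP}^{\mathrm{NP}^{\mathrm{PP}}}\subseteq\mathrm C_3\mathrm P.$$

So $\mathrm C_4\mathrm P=\mathrm C_3\mathrm P$, and the hierarchy collapses. ∎

## 6. Proofs of Theorems A and B

### 6.1 Passing to level one

Consider the quiver Hecke superalgebra of type $A_{2l}^{(2)}$ over $\mathbb C$, or the quiver Hecke algebra of type $A_{p-1}^{(1)}$ over $\mathbb F_p$. Let $\Lambda$ be the basic weight. Deleting the node of $\Lambda$ leaves the *finite nodes*. They are even and form a diagram of type $C_l$ or $A_{p-1}$. We use two known results.

**(K1)** [KL, LV, KK; BK1, KKT, KKO in the super case.] Characters multiply by the shuffle product under induction $\circ$. For simple $D$, the module $D\circ L(i)$ has a simple head $\tilde f_iD$. Every simple module on which the $x_k$ are nilpotent is obtained from the trivial module by these operators. The simple modules of the cyclotomic quotients for $\Lambda$ form the crystal $B(\Lambda)$.

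**(K2)** [KKT, BK2.] These simple modules correspond to the simple supermodules of $\mathcal H^c_r$ with $q$ of order $2l+1$, respectively to the simple $\mathbb F_p\mathfrak S_r$-modules. Write $D[\mathbf i]$ for the simultaneous generalized Jucys–Murphy eigenspace with residue sequence $\mathbf i$. Then the *formal character* $\mathbf i\mapsto\dim D[\mathbf i]$ is a positive integer multiple of the quiver Hecke character.

**Lemma 7.** *Let $L$ be a simple module supported on the finite nodes, with words of length $N$ and nilpotent $x_k$. There are a simple module $D$ as in (K2), a word $\mathbf i$ and an integer $c>0$ such that*

$$\dim D[\mathbf i\mathbf j]=c\,\dim e(\mathbf j)L\qquad\text{for all }\mathbf j.$$

*Both $r$ and $\log c$ are polynomially bounded in $N$ and the rank.*

*Proof.* The Weyl group orbit of $\Lambda$ consists of the weights $\Lambda+\gamma-\tfrac12(\gamma,\gamma)\delta$. Here $\gamma$ runs over $\mathbb Z^l$, respectively over the root lattice of $A_{p-1}$. Choose $\gamma$ of polynomial size with $\langle\alpha_i^\vee,\gamma\rangle>2N$ at every finite node $i$.

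The resulting weight is $\Lambda-\alpha$ with $\alpha$ of polynomial height. Let $D_0$ be the simple cyclotomic module of this weight. Since the weight is extremal, $\Lambda-\alpha+\alpha_i$ is not a weight for any finite node $i$. So no word of $D_0$ ends in a finite node. The shuffle formula then gives

$$\operatorname{Res}_{\alpha,\beta}(D_0\circ Z)=D_0\boxtimes Z\tag{9}$$

for every module $Z$ whose content $\beta$ is supported on the finite nodes.

Write $L=\tilde f_{j_N}\cdots\tilde f_{j_1}\mathbf 1$. Let $L^k$ and $D^k$ be the results of applying the first $k$ of these operators to $\mathbf 1$ and to $D_0$. At every step the weight pairs positively with the relevant coroot. So every $D^k$ is cyclotomic.

We claim that $\operatorname{Res}D^k=D_0\boxtimes L^k$. Assume this for $k$. By adjunction, $D^{k+1}$ is a quotient of $D_0\circ L^k\circ L(j_{k+1})$. By (9), its restriction is $D_0\boxtimes Z$ for a nonzero quotient $Z$ of $L^k\circ L(j_{k+1})$.

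A simple submodule $Z'\subseteq Z$ gives a surjection $D_0\circ Z'\to D^{k+1}$. Applying (9) again gives $Z=Z'$. Hence $Z=L^{k+1}$, which proves the claim.

Let $D$ correspond to $D^N$, and let $\mathbf i$ be any word of $D_0$. The bound on $c$ follows from $\dim D\le2^rr!$. ∎

**Proof of Theorem A(2).** Apply Lemma 7 to $L_m$ over $\mathbb C$. We obtain simple $\mathcal H^c_r$-supermodules $D_m$ with

$$\dim D_m[\mathbf i_m\mathbf j_A]=c_m\,[\operatorname{per}A\ne0].\tag{10}$$

Now use Proposition 6. ∎

### 6.2 The quantum queer supergroup

Let $q$ have order $2l+1$. Let $e\in\mathcal Q_q(r,r)$ be the idempotent of weight $(1^r)$, so that $e\mathcal Q_q(r,r)e=\mathcal H_r^c$. There is a simple supermodule $\mathbf L_m$ with $e\mathbf L_m=D_m$. We show how its weight multiplicities determine the formal character of $D_m$.

Let $\mathrm{Sym}_r$ be the space of rational symmetric functions of degree $r$. Let $\Gamma_r$ be the span of the power sums $p_\rho$ with all parts odd. It is also spanned by the Schur functions $Q_\lambda$ with $\lambda$ strict. Let $\pi:\mathrm{Sym}_r\to\Gamma_r$ be the projection killing the other $p_\rho$. Write $G(-)$ for rational Grothendieck groups, ignoring parity shifts, and $\mathcal H_r\subset\mathcal H_r^c$ for the Hecke algebra.

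We use the following known facts.

* The map $\theta:\mathrm{Sym}_r\to G(\mathcal H_r)$ taking $s_\lambda$ to the Specht class has kernel spanned by the $p_\rho$ with a part divisible by $2l+1$ (see [Ar]). For a module $X$ over the $q$-Schur algebra, $[eX]=\theta(\operatorname{ch}X)$.
* The generic simple $\mathcal H_r^c$-supermodules $U^\lambda$ are indexed by strict partitions. The restriction of $U^\lambda$ to $\mathcal H_r$ has Frobenius characteristic $2^{-\lfloor\ell(\lambda)/2\rfloor}Q_\lambda$. Its specialization $\bar U^\lambda$ satisfies $\dim\bar U^\lambda[\mathbf i]=2^{r-\lfloor\ell(\lambda)/2\rfloor}g_\lambda(\mathbf i)$, where $g_\lambda(\mathbf i)$ counts standard shifted tableaux with residue sequence $\mathbf i$ [JN, WW].
* The dimension of $G(\mathcal H_r^c)$ is the number of partitions of $r$ into odd parts not divisible by $2l+1$ [BK1].

**Proof of Theorem A(1).** Define $\kappa:\Gamma_r\to G(\mathcal H_r^c)$ by $\kappa(Q_\lambda)=2^{\lfloor\ell(\lambda)/2\rfloor}[\bar U^\lambda]$. Then $\operatorname{Res}\circ\kappa=\theta|_{\Gamma_r}$. The rank of this composite equals $\dim G(\mathcal H_r^c)$. So $\kappa$ is surjective and $\ker\kappa=\Gamma_r\cap\ker\theta$.

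Choose $g\in\Gamma_r$ with $\kappa(g)=[D_m]$. Induction from $\mathcal H_r$ to $\mathcal H_r^c$ maps the $q$-Schur algebra to $\mathcal Q_q(r,r)$ and preserves the weight idempotents. Therefore

$$\theta(\operatorname{ch}\mathbf L_m)=[\operatorname{Res}D_m]=\theta(g).$$

Since $\pi$ preserves $\ker\theta$ and fixes $g$, we get $\pi(\operatorname{ch}\mathbf L_m)-g\in\ker\kappa$. Consequently

$$\dim D_m[\mathbf i]=2^r\sum_\lambda c_\lambda\,g_\lambda(\mathbf i),\qquad\text{where }\pi(\operatorname{ch}\mathbf L_m)=\sum_\lambda c_\lambda Q_\lambda.\tag{11}$$

After multiplication by $r!$, this is a GapP transform of the weight multiplicities. It is the composite of the following steps.

1. Pass from monomial to Schur functions, applying (G1) to the Kostka matrix.
2. Pass to power sums by the Murnaghan–Nakayama rule. The denominators divide $r!$.
3. Discard the $p_\rho$ with an even part.
4. Expand the others in the functions $2^{-\ell(\lambda)}Q_\lambda$. Their monomial coefficients count marked shifted tableaux and form a unitriangular matrix on strict partitions, so (G1) applies.
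5. Sum against $2^{r-\ell(\lambda)}g_\lambda(\mathbf i)$.

So a counting formula for the weight multiplicities of $\mathbf L_m$ gives one for (10). ∎

### 6.3 Category $\mathcal O$

For even $n$, the half-integer Verma supermodules $M(\mathbf b)$ of $\mathfrak q_n$ are indexed by $\mathbf b\in\mathbb Z^n$. By [BD], their category $\mathcal O$ carries a categorical action of type $C_\infty$. The functors $E_i,F_i$ act on Verma classes as the Chevalley generators act on the basis $v_{\mathbf b}$ of $V^{\otimes n}$. Here $e_iv_j=v_{j-1}$ if $j=1\pm i$, and $e_iv_j=0$ otherwise. We restrict the action to the nodes $0,\dots,l-1$.

We use two general facts about categorical actions.

* The kernel of each $e_i$ on the Grothendieck group is spanned by classes of simple objects [CR].
* Let $\mathcal L_0$ be simple and killed by every $E_i$. Then the endomorphism algebra of $P=\bigoplus_{\mathbf j}F_{\mathbf j}\mathcal L_0$, summed over words of a fixed content, is the cyclotomic quiver Hecke algebra for the weight of $\mathcal L_0$ [R1, R2, KK].

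**Proof of Theorem A(3).** Let $N$ be the length of the words of $L_m$. Let $n$ be the size of the partition $(2lN,\dots,4N,2N)$.

The labels in $\{1-l,\dots,0\}^n$ form a finite union of finite blocks. Their span is killed by $e_0$, and is the $n$-th tensor power of the natural $\mathfrak{sl}_l$-module. It contains a highest weight vector for our partition. By the first fact, there is a simple $\mathcal L_0=L(\mathbf b_0)$ killed by $E_0,\dots,E_{l-1}$ whose weight takes the value $2N$ on each of these coroots.

Since $x_1^NL_m=0$, the second fact makes $L_m$ a simple $\operatorname{End}(P)$-module. We identify left and right modules using $*$.

Let $E_{\mathbf j}$ be adjoint to $F_{\mathbf j}$. The commutation isomorphisms between the $E$'s and $F$'s show that $E_{\mathbf j}P$ is a direct sum of copies of $\mathcal L_0$. Hence the functor

$$\operatorname{Hom}(P,-)=\bigoplus_{\mathbf j}\operatorname{Hom}(\mathcal L_0,E_{\mathbf j}-)$$

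is exact on the abelian category of subquotients of finite sums of copies of $P$. So $P$ is projective in that category. It therefore has a simple quotient $\mathcal L_m$ with $\operatorname{Hom}(P,\mathcal L_m)=L_m$. Thus

$$E_{\mathbf j}\mathcal L_m\cong\mathcal L_0^{\oplus\dim e(\mathbf j)L_m}.$$

As $\mathcal L_m$ is a quotient of some $F_{\mathbf j}M(\mathbf b_0)$, its label lies in $\{1-l,\dots,l\}^n$.

Write $\operatorname{ch}\mathcal L_m=\sum a_{\mathbf b}\operatorname{ch}M(\mathbf b)$. The functor $E_{\mathbf j}$ is exact and shifts weights by a bounded amount, so it can be applied termwise. Taking the coefficient of $M(\mathbf b_0)$ gives

$$[\operatorname{per}A\ne0]=\sum_{\mathbf b\in\{1-l,\dots,l\}^n}a_{\mathbf b}\cdot\big(\text{coefficient of }v_{\mathbf b_0}\text{ in }e_{\mathbf j_A}v_{\mathbf b}\big).$$

The last factor counts paths of length $N$, so it is in #P. Proposition 6 now applies.

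Finally, the $a_{\mathbf b}$ are entries of the inverse of the unitriangular matrix $[M(\lambda):L(\mu)]$. Chains between the weights involved have polynomial length and polynomially bounded entries. So (G1) gives the last assertion of Theorem A. ∎

### 6.4 Symmetric groups

**Proof of Theorem B.** Suppose that the decomposition numbers are in GapP. The decomposition matrix restricted to $p$-regular partitions is unitriangular, and formal characters of Specht modules count standard tableaux. By (G1), the function $(p,\mu,\mathbf i)\mapsto\dim D^\mu[\mathbf i]$ is in GapP.

For large $m$, take the first $m^2$ primes greater than $l(2m)$. They are polynomially bounded, and their product exceeds $m!$.

Let $p$ be one of them and let $A\in\mathcal A_m$. Replace the edge of weight $-1$ by an acyclic graph with $p-1$ paths, adding loops as in §5. After padding, we get $A_p\in\mathcal A_{2m}^+$ with $\operatorname{per}A_p\equiv\operatorname{per}A\pmod p$.

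Theorem C in type A and Lemma 7 give a simple module $D_p$ for a symmetric group of polynomial degree, a word $\mathbf i_p$ and an integer $c_p>0$, all independent of $A$, with

$$\dim D_p[\mathbf i_p\mathbf j_{A_p}]=c_p\,[\,p\nmid\operatorname{per}A\,].$$

Since $|\operatorname{per}A|\le m!$, it follows that

$$\prod_p\big(c_p-\dim D_p[\mathbf i_p\mathbf j_{A_p}]\big)=\Big(\prod_pc_p\Big)\,[\operatorname{per}A=0].$$

Put the primes, the labels of the $D_p$, the words $\mathbf i_p$ and the numbers $c_p$ into the string $a_m$. This gives a counting formula for $[\operatorname{per}A\neq0]$, and Proposition 6 finishes the proof. ∎
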